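\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\TT}{\mathbb{T}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\les}{\lesssim}
\newcommand{\sK}{\mathsf{K}}
\newcommand{\sR}{\mathsf{R}}
\newcommand{\sC}{\mathsf{C}}
\newcommand{\sX}{\mathsf{X}}
\newcommand{\fbi}{f_\infty^{\mathrm{bi}}}
\newcommand{\den}[1]{\langle #1\rangle}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Mean field asymptotics for random Euclidean matching problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the value of the limiting constant for the bipartite matching of uniform random points in a $d$-dimensional cube, when the cost is a power $p\ge1$ of the distance. We prove that in every dimension $d\ge3$ the normalized constant is at least the M\'ezard--Parisi constant of the assignment problem with independent costs. We also prove that the difference is $(4/(3\sqrt3))^{d+o(d)}$ as $d\to\infty$, uniformly for $p=O(d)$. In particular, for $p=d$ the constant converges exponentially fast to $\pi^2/6$. The proofs rest on an interpolation between the two models, on correlation inequalities for the dual variables and on an expansion argument.
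\end{abstract}
\maketitle

\section{Introduction}
The aim of this paper is to compare the random Euclidean matching problem with its mean field model, and to find the exponential order of the error made by replacing one with the other.

Let $(X_i)_{i\ge1}$ and $(Y_i)_{i\ge1}$ be independent uniform points in $[0,1]^d$. Goldman and Trevisan \cite{GoTr} proved that for all $d\ge3$ and $p\ge1$ the limit
\[
\fbi(p,d)=\lim_{n\to\infty}n^{\frac pd}\,\EE\Big[\frac1n\min_\pi\sum_{i=1}^n|X_i-Y_{\pi(i)}|^p\Big]
\]
exists, where $\pi$ ranges over permutations. The case $p<d/2$ was known before, see \cite{DoYu,BaBo}. Recent works treat the limit in dimension two \cite{AGGT}, the role of boundary conditions \cite{HuWa} and the fluctuations of the quadratic cost \cite{FeMo,Fe}. Much less is known about the value of $\fbi$, on which sub-additivity gives little information. The main result that we know of is due to Talagrand \cite{Ta}: if $\omega_d$ is the volume of the unit ball, then $\omega_d^{1/d}\fbi(1,d)=1+O(\log d/d)$.

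In statistical physics the value is predicted by treating the $n^2$ distances as independent. For $q>0$, let $c_{ij}$ be independent with $\PP[c_{ij}\le u]=u^q/n$ for $0\le u\le n^{1/q}$. Then
\[
\frac1n\min_\pi\sum_{i=1}^nc_{i\pi(i)}\longrightarrow\beta(q)\qquad\text{in probability},
\]
where $\beta(q)$ is given by the integral equation of M\'ezard and Parisi \cite{MePa85}. This was proved by Aldous \cite{Al} for $q=1$, where $\beta(1)=\pi^2/6$, and by W\"astlund \cite{Wa} and Larsson \cite{La} for the other values. For $q=d/p$, the law of $c_{ij}$ near zero is that of $(n\omega_d)^{p/d}|X_i-Y_j|^p$. M\'ezard and Parisi \cite{MePa88} proposed to recover the Euclidean constant from the mean field one by adding corrections indexed by polygons, see also \cite{LPS}. Each of these corrections is exponentially small in $d$. On the other hand, simulations of the non-bipartite problem were read in \cite{BoMa,HBM} as evidence for a relative error of order $d^{-2}$.

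Our first result is that the mean field value is a lower bound in every dimension.

\begin{theorem}\label{theo:lower}
For every $d\ge3$ and $p\ge1$,
\[
\omega_d^{p/d}\fbi(p,d)\ge\beta(d/p).
\]
\end{theorem}

Our main result gives the size of the gap. Throughout, $\kappa=\frac4{3\sqrt3}=0.7698\ldots$

\begin{theorem}\label{theo:main}
For every $A\ge1$, as $d\to\infty$ and uniformly in $1\le p\le Ad$,
\[
\omega_d^{p/d}\fbi(p,d)=\beta(d/p)+\kappa^{d}e^{o(d)}.
\]
In particular, $\omega_d\fbi(d,d)=\frac{\pi^2}6+\kappa^de^{o(d)}$.
\end{theorem}

Thus, for fixed $p$, the mean field model gives $\fbi(p,d)$ to all orders in $1/d$. Up to sub-exponential factors, $\kappa^d$ is the probability that the sum of three independent uniform points of the unit ball lies in the ball. The error therefore has the order of the quadrilateral, which is the shortest polygon of a bipartite graph. We do not identify the factor $e^{o(d)}$, and our method does not cover the non-bipartite problem.

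Let us describe the proofs. As in \cite{Wa}, we first allow points to remain unmatched at a price. We then turn the red points one at a time into mean field points, in the spirit of the interpolation method for spin glasses \cite{GuTo,BGT}. The gain from adding a red point is small exactly when no nearby blue point has a small dual variable. By Shapley's monotonicity \cite{Sh}, having a small dual variable is an increasing property of the blue points. The Harris inequality then shows that the probability of this void is at least its Poisson value (Lemma \ref{lem:void}). This gives Theorem \ref{theo:lower}.

For Theorem \ref{theo:main} we must bound the correlations between dual variables. It is known that high-dimensional Poisson processes look locally like a tree, see \cite{Pe,HMP}, but this is not enough here, because no rate of decay is available for the influence of distant points. We use instead two facts. The correlations satisfy inequalities of Simon type \cite{Si}, which can be iterated (Lemma \ref{lem:simon}). Moreover, their integral is finite once a few points are given a random outside option (Lemma \ref{lem:average}). Cycles of length four then give the main term.

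It remains to match the points that were left out, at a cost much smaller than $\kappa^d$. For $p$ of order $d$ they cannot be matched to each other directly. We show by an expansion argument that they are very rare, and we conclude with a variant of the flux construction of \cite{GoTr}.

The paper is organized as follows. Section \ref{sec:not} introduces the diluted problems and the interpolating model. Section \ref{sec:main} contains the correlation estimates. In Section \ref{sec:comp} we compare the diluted problems and prove Theorem \ref{theo:lower}. In Section \ref{sec:tail} we bound the density of unmatched points, and in Section \ref{sec:end} we prove Theorem \ref{theo:main}.

\section{Notation and preliminary results}\label{sec:not}
We fix $A\ge1$, assume that $1\le p\le Ad$ and set $q=d/p\in[1/A,d]$. Unless stated otherwise, $C$ and the constants in $\les$ are absolute, and $o(d)$ is uniform in $p$.

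\subsection{Normalization}
We let $dx$ be the Lebesgue measure divided by $\omega_d$, so that a ball $B_r$ has measure $r^d$. Volumes, densities and convolutions refer to this measure. For $n$ red and $n$ blue points in a cube of volume $n$, the expected matching cost per pair converges to $f=\omega_d^{p/d}\fbi(p,d)$. We write $\beta=\beta(q)$.

Let $G_s$ be the density of the centered Gaussian law with covariance $\frac sd\mathrm{Id}$. By Stirling's formula, $G_s\le(e/s)^{d/2}$ and $1_{B_1}\les\sqrt d\,G_1$. Hence $h_l=\sup1_{B_1}^{*l}$, which is non-increasing in $l$, satisfies
\begin{equation}\label{eq:hl}
h_l\le(Cd)^{l/2}(e/l)^{d/2}.
\end{equation}
The intersection of two unit balls whose centers are at distance $r$ lies in a ball of radius $(1-r^2/4)^{1/2}$. Since $\kappa=\max_{r\ge0}r(1-r^2/4)$,
\begin{equation}\label{eq:h4}
h_4\le\|1_{B_1}*1_{B_1}\|_2^2\le\int_0^2(1-r^2/4)^d\,d\,r^{d-1}dr\les d\kappa^d.
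\end{equation}

\subsection{Diluted matchings}
For $\theta\ge1$, the diluted problem is the minimization over partial matchings of the cost of the edges plus $\theta/2$ for each unmatched point. Only edges shorter than $\ell=\theta^{1/p}$ are used, and we set $\Delta=\ell^d=\theta^q$. Adding a point changes the minimum by at most $\theta/2$. A subdivision into cubes therefore shows that the expected minimum divided by $n$ has a limit $f_\theta\le f$. This limit is the same for $n$ points of each color in a cube of volume $n$, and for two Poisson processes of unit intensity on a flat cubic torus $\TT$ of volume $n$.

Let $\eta(\theta)$ be the upper limit, as $n\to\infty$, of the expected density of unmatched red points on $\TT$. The minimum is concave in $\theta$, and its derivative is half the number of unmatched points. Thus $\eta$ is non-increasing and
\begin{equation}\label{eq:deriv}
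0\le f_{\theta'}-f_\theta\le\int_\theta^{\theta'}\eta\qquad\text{for }\theta\le\theta'.
\end{equation}
For the mean field model we use the following result, see \cite{Wa} and, for the bipartite graph and all $q>0$, \cite{La}: the diluted cost per pair converges to a constant $\beta_\theta$, and $\beta_\theta$ increases to $\beta$ as $\theta\to\infty$. The analog of \eqref{eq:deriv} holds for the same reason.

\subsection{An interpolating model}
Fix $t\in[0,1]$, $k\ge1$ and $\eps\in(0,\frac18]$. The blue points form a Poisson process on $\TT^{k+1}$, with uniform intensity of total mass $n$. For $0\le i\le k$, the red points of class $i$ form a Poisson process on $\TT$ of intensity $\rho_i$, where $\rho_0=1-t$ and $\rho_i=t/k$ for $i\ge1$. The weight of the edge between a red point $x$ of class $i$ and a blue point $y=(y_0,\dots,y_k)$ is
\[
w(x,y)=w(y,x)=(\theta-|x-y_i|^p)_+,
\]
and $w=0$ between points of the same color. Every point $z$ also carries an independent mark $\xi_z$, which is zero with probability $1-\eps$ and uniform in $[0,\theta]$ otherwise.

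We call $\Pi$ the resulting Poisson process and $dz$ its intensity measure, so that $z$ includes color, class and mark. Let $W(\Pi)$ be the maximum, over partial matchings with edges of positive weight, of the total weight plus the marks of the unmatched points. Without the marks, $t=0$ is the diluted Euclidean problem. For $t=1$ and $k\to\infty$ the red points lie in distinct classes with high probability, and we obtain the diluted mean field problem with Poisson sample sizes.

Set $U(z,\Pi)=W(\Pi+z)-W(\Pi)\in[0,\theta]$. Distinguishing the possible partners of $z$, we find
\begin{equation}\label{eq:cavity}
U(z,\Pi)=\max\big(\xi_z,\phi(z,\Pi)\big),\qquad\phi(z,\Pi)=\max_{x\in\Pi}\big(w(z,x)-U(x,\Pi-x)\big)_+.
\end{equation}
By translation invariance in each coordinate, the law of $\phi(z,\Pi)$ depends only on the color and class of $z$. The next lemma is classical, see \cite{Sh} for (i).

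\begin{lemma}\label{lem:basic}
\begin{enumerate}
\item[(i)] $\phi(z,\Pi)$ does not increase when a point of the color of $z$ is added to $\Pi$, and does not decrease when a point of the other color is added.
\item[(ii)] Almost surely the optimal matching is unique, and $z\in\Pi$ is unmatched if and only if $\xi_z\ge\phi(z,\Pi-z)$. Adding a point $z$ changes the set of unmatched points by at most $z$ and one other point.
\end{enumerate}
\end{lemma}
\begin{proof}
Claim (i) follows from \eqref{eq:cavity} by induction on the number of points. Two distinct matchings differ at some red point. As a function of its position, the difference of their values vanishes only on a null set, which gives uniqueness and the criterion for being unmatched. Finally, the optimal matchings of $\Pi$ and $\Pi+z$ differ by one alternating path starting at $z$. Indeed, any other component of their symmetric difference could be exchanged, against uniqueness.
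\end{proof}

In particular, erasing the marks changes $\EE[W]/n$ by at most $2\eps\theta$, and the expected density of unmatched points by at most $8\eps$.

We use four standard facts on Poisson processes, see \cite[Ch.\ 4, 18 and 20]{LaPe}. The first is the Mecke formula. The next two are the bounds
\begin{equation}\label{eq:poincare}
\int\big(\EE[\nabla_zF]\big)^2dz\le\Var F\le\int\EE\big[(\nabla_zF)^2\big]dz,\qquad\nabla_zF=F(\Pi+z)-F(\Pi).
\end{equation}
The last is the Harris inequality: two functionals which are both non-decreasing in the blue points and non-increasing in the red points have non-negative covariance.

\section{The main lemmas}\label{sec:main}
We consider the following kernels, which are multiplied by integrating with respect to $dz$:
\begin{align*}
\sK(z,z')&=1_{\{w(z,z')>0\}},\\
\sR(z,z')&=\sup_{s\ge0}\EE\big[|1_{\{\phi(z,\Pi+z')\le s\}}-1_{\{\phi(z,\Pi)\le s\}}|\big],\\
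\sC(z,z')&=\sup_{s,s'\ge0}\big|\Cov\big(1_{\{\phi(z,\Pi)\le s\}},1_{\{\phi(z',\Pi)\le s'\}}\big)\big|.
\end{align*}
We set $\sX=\sC+\sR+\sR^T$, and note that $\int\sK(z,z')dz'=\Delta$. The kernels $\sR$ and $\sC$ also bound the same expressions with strict inequalities, or with $U$ in place of $\phi$.

For a red point $x$ of class $i$ and a blue point $y$ with a random mark, let
\begin{gather*}
F_i(s)=\PP[\phi(x,\Pi)\le s],\qquad D_i=(\sK\sX\sK)(x,x),\\
\Phi(a)=\PP[U(y,\Pi)<a],\qquad\Lambda(s)=\int_0^\Delta\Phi(\theta-s-v^{1/q})dv.
\end{gather*}
By \eqref{eq:cavity}, $\phi(x,\Pi)\le s$ if and only if the count
\[
N=\sum_{y\in\Pi}J_y(\Pi-y),\qquad J_y(\Pi)=1_{\{U(y,\Pi)<w(x,y)-s\}},
\]
vanishes, and $\EE[N]=\Lambda(s)$. The following is a version of the Poisson approximation for positively related events, see \cite{BHJ}.

\begin{lemma}\label{lem:void}
Let $\tilde\Lambda$ be the conditional expectation of $N$ given the red points. Then
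\[
e^{-\Lambda(s)}\le\EE\big[e^{-\tilde\Lambda}\big]\le F_i(s)\le e^{-\Lambda(s)}+D_i.
\]
\end{lemma}
\begin{proof}
Write $\Lambda=\Lambda(s)$ and $g(u)=\EE[(1-u)^N]$ for $u\in[0,1]$. By the Mecke formula,
\[
-g'(u)=\int\EE\big[J_y(\Pi)(1-u)^{N_y}\big]dy,\qquad N_y=\sum_{y'\in\Pi}J_{y'}(\Pi-y'+y).
\]
By Lemma \ref{lem:basic}, $N_y\ge N$, and both $J_y$ and $N$ are non-decreasing in the blue points and non-increasing in the red points. The Harris inequality gives $-g'\le\Lambda g$, hence $g(1)\ge e^{-\Lambda}$. The same argument applies conditionally on the red points. With Jensen's inequality this proves the first two inequalities.

For the last one, we use $(1-u)^{N_y}\ge(1-u)^N-(N_y-N)$ and apply the Harris inequality to $J_y$ and $N+(1-u)^N$, which is a non-decreasing function of $N$. This gives
\[
-g'\ge\Lambda g-\Big(\int\EE[J_yN_y]dy-\Lambda^2\Big).
\]
The term in parentheses equals
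\[
\iint\Big(\EE[J_y(\Pi+y')J_{y'}(\Pi+y)]-\EE[J_y]\EE[J_{y'}]\Big)dy\,dy'\le D_i,
\]
so that $g(1)\le e^{-\Lambda}+D_i$.
\end{proof}

\begin{lemma}\label{lem:simon}
We have $\sR\le\sK+\sK\sR$ and $\sC\le\sK(\sC+\sR^T)$.
\end{lemma}
\begin{proof}
Let $z$ have either color. As above, $\{\phi(z,\Pi)\le s\}=\{N=0\}$, where $N=\sum_{x\in\Pi}J_x(\Pi-x)$ and only points with $\sK(z,x)=1$ contribute. The change of $1_{\{N=0\}}$ when $z'$ is added is at most
\[
|\nabla_{z'}N|\le\sK(z,z')+\sum_{x\in\Pi}|J_x(\Pi-x+z')-J_x(\Pi-x)|.
\]
The Mecke formula gives the first inequality.

Let now $I=1_{\{\phi(z',\Pi)\le s'\}}$. The functionals $1_{\{N\ge1\}}$ and $N-1_{\{N\ge1\}}$ are monotone in the same direction. By the Harris inequality their covariances with $I$ have the same sign, so that $|\Cov(1_{\{N=0\}},I)|\le|\Cov(N,I)|$. The second inequality follows from
\[
\Cov(N,I)=\int\Big(\Cov(J_x,I)+\EE[J_x\nabla_xI]\Big)dx.\qedhere
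\]
\end{proof}

For $\tau\in(0,1)$ we set $\varpi(\tau)=2d\Delta\tau^{1/A}$. The set of $v\in[0,\Delta]$ for which $v^{1/q}$ lies in a given interval of length $\tau\theta$ has measure at most $\Delta\max(q\tau,\tau^q)\le\varpi(\tau)$. By \eqref{eq:cavity}, a union bound and translation invariance, we get
\begin{equation}\label{eq:anti}
\PP[s<\phi(z,\Pi)\le s+\tau\theta]\le\varpi(\tau)\qquad\text{for all }s\ge0.
\end{equation}

\begin{lemma}\label{lem:average}
Let $H$ be a kernel supported on pairs of points of the same color, with $0\le H\le h$ and $\iint H\le n$. Then, for every $\tau\in(0,1)$,
\[
\frac1n\iint H(z,z')\sX(z,z')\,dz\,dz'\les\frac h{\eps^2\tau^2}+\varpi(\tau).
\]
\end{lemma}
\begin{proof}
We fix a color, and let $z,z'$ range over this color. Write $\phi_z=\phi(z,\Pi)$ and
\[
Z=\sum_{z\in\Pi}1_{\{\xi_z>\phi(z,\Pi-z)\}},\qquad\bar Z=\eps\int\Big(1-\frac{\phi_z}\theta\Big)dz.
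\]
Since $Z$ counts the unmatched points with a positive mark, it changes by at most two when any point is added. Thus $\Var Z\le8n$ by \eqref{eq:poincare}. By the Mecke formula and monotonicity,
\[
\frac\eps\theta\int\EE|\nabla_{z'}\phi_z|\,dz\le\EE[\nabla_{z'}Z]\le2,\qquad
\Cov(Z,\bar Z)=\int\EE\big[1_{\{\xi_z>\phi_z\}}(\bar Z(\Pi+z)-\EE\bar Z)\big]dz\ge\Var\bar Z.
\]
Hence $\Var\bar Z\le\Var Z$, that is $\iint\Cov(\phi_z,\phi_{z'})\le8n\theta^2/\eps^2$, and the integrand is non-negative. It remains to observe that
\[
\sR(z,z')\le\varpi(\tau)+\frac{\EE|\nabla_{z'}\phi_z|}{\tau\theta},\qquad\sC(z,z')\le2\varpi(\tau)+\frac{\Cov(\phi_z,\phi_{z'})}{(\tau\theta)^2}.
\]
The first bound follows from \eqref{eq:anti} and $\nabla_{z'}\phi_z\le0$. For the second, we use \eqref{eq:anti} to raise the levels $s,s'$ by at most $\tau\theta$, and we average over these shifts. The covariances of the indicators are non-negative, and their integral over all levels is $\Cov(\phi_z,\phi_{z'})$.
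\end{proof}

We define $\theta_*$ by $\theta_*^q=e^{\sqrt d}$. For this choice both $\Delta$ and $\theta_*$ are $e^{o(d)}$.

\begin{proposition}\label{prop:D}
Let first $k\to\infty$ and then $n\to\infty$. Uniformly in $t$:
\begin{enumerate}
\item[(i)] $D_1\to0$, for all fixed $d,p,\theta,\eps$;
\item[(ii)] $\limsup D_0\le\kappa^de^{o(d)}$, if $\theta=\theta_*$ and $\eps=e^{-Bd}$ for a fixed $B\ge1$.
\end{enumerate}
\end{proposition}
\begin{proof}
\textit{Step 1.} [Counting paths] Let $x$ be a red point of class $i$. We claim that, for $l\ge4$, for $a,b\ge1$ with $\max(a,b)\ge3$, and for $n$ large,
\begin{equation}\label{eq:paths}
\sK^l(x,x)\le\Delta^l\Big(\rho_ih_l+\frac1n\Big),\qquad\int_\TT\sK^a(x,z)\sK^b(x,z')dx\le\Delta^{a+b}\Big(\rho_ih_{a+b}+\frac1n\Big).
\end{equation}
Both quantities are integrals over alternating paths. If all red points of the path have class $i$, we obtain a convolution power of $1_{B_\ell}$, multiplied by at least one factor $\rho_i$. Otherwise, some blue point of the path lies between two red points of different classes. Integrating over it gives $\Delta^2/n$, wherever its neighbors are, and each remaining edge contributes a factor $\Delta$. This proves \eqref{eq:paths}.

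\smallskip
\textit{Step 2.} [Iteration] Let $j\ge4$ be even and $j'\in\{j,j+1\}$. By Lemma \ref{lem:simon},
\[
\sR\le\sum_{l=1}^{j'}\sK^l+\sK^{j'}\sR,\qquad\sC\le\sK^j\sC+\sum_{l=1}^j\sK^l\sR^T.
\]
We insert these bounds in $(\sK\sX\sK)(x,x)$ and expand each $\sR$ and $\sR^T$ once, choosing $j'$ so that the remainder contains an even number of factors $\sK$. Since $\sK^l(x,x)=0$ for odd $l$, we bound $D_i$ by $O(j^2)$ terms of two kinds. The first kind is $\sK^l(x,x)$ with $4\le l\le2j+3$. The second is $(\sK^a\sX\sK^b)(x,x)$ with $a+b\le2j+3$ even and $\max(a,b)>j$.

A term of the second kind does not depend on the position of $x$. We average over this position and apply Lemma \ref{lem:average} to the second kernel in \eqref{eq:paths}, divided by $\Delta^{a+b}$. Altogether,
\[
D_i\les j^2\Delta^{2j+3}\Big(\rho_ih_4+\frac{\rho_ih_j+1/n}{\eps^2\tau^2}+\varpi(\tau)\Big).
\]
Since $\rho_1\le1/k$ and $\tau$ is arbitrary, (i) follows. For (ii), we take $\tau=e^{-Ad}$. By \eqref{eq:hl} we can fix $j=j(A,B)$ such that $h_j\le\eps^2\tau^2e^{-d}$ for large $d$. We conclude by \eqref{eq:h4}, since $e^{-1}<\kappa$.
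\end{proof}

From now on we omit the errors which vanish, uniformly in $t$, as $k\to\infty$ and then $n\to\infty$. With this convention, Lemma \ref{lem:void} and Proposition \ref{prop:D} give
\begin{equation}\label{eq:F1}
F_1=e^{-\Lambda}\le F_0\le e^{-\Lambda}+D_0.
\end{equation}

\section{Comparison with the mean field model}\label{sec:comp}
The derivative of $\EE[W]/n$ in $t$ is the expectation of $U$ for a red point of class $1$, minus the same expectation for class $0$. By \eqref{eq:cavity} and \eqref{eq:F1},
\begin{equation}\label{eq:interp}
f_\theta-\beta_\theta=\int_0^1\!\int_0^\theta\PP[\xi\le s]\big(F_0(s)-e^{-\Lambda(s)}\big)ds\,dt+O(\eps\theta).
\end{equation}

\begin{proof}[Proof of Theorem \ref{theo:lower}]
The integrand in \eqref{eq:interp} is non-negative. Letting $\eps\to0$ we get $f\ge f_\theta\ge\beta_\theta$, and we let $\theta\to\infty$.
\end{proof}

\begin{proposition}\label{prop:gap}
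We have $f_{\theta_*}-\beta_{\theta_*}=\kappa^de^{o(d)}$.
\end{proposition}
\begin{proof}
Let $\theta=\theta_*$ and $\eps=e^{-d}$. The upper bound follows from \eqref{eq:interp}, \eqref{eq:F1} and Proposition \ref{prop:D}. For the lower bound it suffices to show that, for each $t\le\frac12$, we have $F_0(s)-e^{-\Lambda(s)}\ge\kappa^de^{-o(d)}$ on a set of levels $s$ of measure at least $e^{-o(d)}$.

\smallskip
\textit{Step 1.} [The quadrilateral] We place the red point $x$ of Lemma \ref{lem:void} at the origin, in class $0$. Since $0\le\tilde\Lambda\le\Delta$ and $e^{-u}-1+u\ge u^2/(2+|u|)$, that lemma gives
\begin{equation}\label{eq:jensen}
F_0(s)-e^{-\Lambda(s)}\ge\frac{e^{-\Lambda(s)}}{2+\Delta}\Var\tilde\Lambda.
\end{equation}
For a blue point $y$ and a red point $z$ of class $0$, with random marks and $y_0-z=u$, let
\[
r(u,a)=\PP\big[U(y,\Pi)<a,\ U(z,\Pi)\le\theta-|u|^p-a\big].
\]
On this event $U(y,\Pi+z)\ge a$, by \eqref{eq:cavity}. Therefore, averaging over the mark of $z$,
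\[
-\EE[\nabla_z\tilde\Lambda]\ge g(z):=\int r(y_0-z,\theta-s-|y_0|^p)dy_0.
\]
Only $|y_0|\le\ell$ and $|u|\le\ell$ contribute. If the cosine of the angle between $y_0$ and $u$ is at least $1/3$, then $|z|=|y_0-u|\le2\ell/\sqrt3$. The integrand depends on $y_0$ only through $|y_0|$ when $u$ is fixed, and these directions form a fraction $(8/9)^{d/2}e^{o(d)}$ of the sphere. Hence at least this fraction of $m(s)=\int g$ lies in a ball of volume $(4/3)^{d/2}\Delta$. By \eqref{eq:poincare} and the Cauchy--Schwarz inequality,
\begin{equation}\label{eq:var}
\Var\tilde\Lambda\ge\frac12\int g^2\ge\Big(\frac89\Big)^d\Big(\frac34\Big)^{d/2}e^{-o(d)}m(s)^2=\kappa^de^{-o(d)}m(s)^2.
\end{equation}

\textit{Step 2.} [A lower bound for $m$] By Lemma \ref{lem:simon}, $\int\sK(z,y)\sC(z,y)dy\le D_0$, so that
\[
\int r(u,a)du\ge\Phi(a)\int\PP[U(z,\Pi)\le\theta-|u|^p-a]du-D_0.
\]
Let $a>0$. The last integral can only decrease if $z$ is taken in another class, since $F_1\le F_0$. By a union bound it is thus at least $\PP[\phi(y,\Pi)\ge a]\ge1-\Phi(a)-\eps$. With $\psi(v)=\Phi(\theta-s-v^{1/q})$, we get
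\begin{equation}\label{eq:m}
m(s)\ge\int_0^\Delta\psi(1-\psi)dv-\Delta(D_0+\eps).
\end{equation}

\textit{Step 3.} [Choice of the levels] The expected density $\eta'$ of unmatched points is the same for both colors. By Lemma \ref{lem:basic} and \eqref{eq:F1}, as $d\to\infty$ we have $\eta'=\Phi(0+)+o(1)=e^{-\Lambda(0)}+o(1)$. Since $\Lambda(0)\ge\Delta\Phi(0+)$, it follows that $\Phi(0+)\to0$ and $\Lambda(0)\to\infty$.

Let $\tau=(100d\Delta)^{-A}=e^{-o(d)}$. By \eqref{eq:anti} and the bound preceding it, $\Phi$ and $\Lambda$ are continuous on $(0,\theta]$ and vary by less than $1/8$ on intervals of length $\tau\theta$. As $\Lambda(\theta)=0$, the levels $s$ with $\frac18\le\Lambda(s)\le\frac14$ have measure at least $\tau$.

Fix such a level. Then $\psi$ is non-increasing and $\int\psi\ge\frac18$. If $\psi(\frac1{16})\le\frac34$, then $\int\psi(1-\psi)\ge\frac1{64}$. Otherwise, $\psi$ crosses $[\frac14,\frac34]$ in the range $v\ge\frac1{16}$, where $v^{1/q}$ has derivative at most $16\theta/q$. This takes an interval of length at least $q\tau/16$. In both cases \eqref{eq:m} gives $m(s)\ge e^{-o(d)}$, and we conclude by \eqref{eq:jensen} and \eqref{eq:var}.
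\end{proof}

\section{The density of unmatched points}\label{sec:tail}
For $t\in\{0,1\}$ the two colors play symmetric roles, so that $\phi$ has the same distribution function $F$ for both. We set $D=D_0$ if $t=0$ and $D=0$ if $t=1$. The density of unmatched points in the model without marks is at most $F(0)+9\eps$.

\begin{lemma}\label{lem:boot}
Let $t\in\{0,1\}$. If $\Delta$ exceeds an absolute constant and $D\le\Delta^{-1/2}$, then
\[
F(\theta^{1/4}-1)\le\Delta^{-1/3}\qquad\text{and}\qquad F(0)\le D+e^{-\Delta^{1/4}/8}.
\]
\end{lemma}
\begin{proof}
Let $s=\theta^{1/4}-1$, so that $\theta-2s\ge\theta^{1/2}$. Then $\Lambda(s)\ge(1-\eps)F(s)\Delta^{1/2}$, and \eqref{eq:F1} gives $F(s)\le\Delta^{-1/2}+\exp(-F(s)\Delta^{1/2}/2)$. This implies the first bound.

Let $s'=s+4^{-1/q}$, which satisfies $\Delta^{1/4}/4\le(s')^q\le\Delta^{1/4}$. By \eqref{eq:cavity} and a union bound,
\[
\PP[\phi\ge\theta-s']\le\int_0^\Delta F(s'-v^{1/q})dv\le\frac14+(s')^qF(s)\le\frac14+\Delta^{-1/12}.
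\]
Hence $\Phi(\theta-s')\ge\frac12$ and $\Lambda(0)\ge\Delta^{1/4}/8$. We conclude by \eqref{eq:F1}.
\end{proof}

Taking $t=1$ and $\eps\to0$, we deduce that for large $d$,
\begin{equation}\label{eq:mftail}
0\le\beta-\beta_{\theta_*}\le\int_{\theta_*}^\infty e^{-\theta^{q/4}/8}d\theta\le e^{-d}.
\end{equation}
Taking $t=0$ and $\eps=e^{-d}$, we get
\begin{equation}\label{eq:etastar}
\eta(\theta_*)\le\kappa^de^{o(d)}.
\end{equation}
In the rest of this section $t=0$, and we identify a blue point with its position $y_0$. The following simple bound is sufficient when $q$ is large.

\begin{lemma}\label{lem:direct}
For every $\theta\ge1$, $\eta(\theta)\les2^{d/2}\theta^{-q/2}$.
\end{lemma}
\begin{proof}
We work without marks. Let $\nu$ be the difference between the counting measures of the unmatched red and blue points, so that $\EE[\nu]=0$. An open ball $B$ of radius $\ell/2$ and volume $V=2^{-d}\theta^q$ cannot contain unmatched points of both colors. Thus $\EE[\nu(B)^2]\ge(\eta_nV)^2$, where $\eta_n$ is the expected density of unmatched red points. On the other hand, adding a point changes $\nu$ by at most two Dirac masses. Averaging \eqref{eq:poincare} over the center of $B$, we get $\EE[\nu(B)^2]\les V$.
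\end{proof}

When $q$ is bounded we need two further estimates. Both express that the level sets of the dual variables expand, because they cannot cluster in large balls.

\begin{proposition}\label{prop:sparse}
Let $A',B\ge1$. If $q\le A'$ and $d$ is large in terms of $A,A',B$, then $\eta(\theta_*)\le10e^{-Bd}$.
\end{proposition}
\begin{proof}
Let $\theta=\theta_*$, $\eps=e^{-Bd}$ and $c=d^{2/q}$. Let $K$ be the uniform probability density on the ball of volume $d^2$, whose radius is $c^{1/p}$. For $0\le s\le(d^2-1)c$, set
\[
\chi(y)=1_{\{\phi(y,\Pi)\ge\theta-c-s\}},\qquad b=\EE[\chi(y)].
\]
By a union bound,
\begin{equation}\label{eq:b}
b\le(s+c)^qF(s+c)\le d^{2A'+2}F(s+c).
\end{equation}
If $\phi(x,\Pi)\le s$, then every blue point $y$ in the ball of volume $d^2$ around $x$ satisfies $U(y,\Pi-y)\ge\theta-c-s$. There are at least $d^2/2$ blue points in this ball, except with probability $e^{-d^2/8}$. We count the pairs of such points with the Mecke formula. Since adding a blue point decreases $U(y,\cdot)$, we obtain
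\begin{equation}\label{eq:second}
F(s)\le e^{-d^2/8}+5\,\EE\big[(K*\chi(x)+\eps)^2\big]\les\eps^2+b^2+\mathcal V(1),
\end{equation}
where $\mathcal V(l)=\Var(K^{*l}*\chi(x))$.

Expanding the stationary field $\chi$ in Fourier series shows that $\mathcal V$ is log-convex, and $\mathcal V(0)\le b$. By Lemma \ref{lem:average}, $\mathcal V(T)\les h_{2T}(\eps\tau)^{-2}+\varpi(\tau)$. We take $\tau=\eps^{3A}$ and use \eqref{eq:hl} to fix $T=T(A,B)$ such that $\mathcal V(T)\le\eps^2$ for large $d$. Then $\mathcal V(1)\le b^{1-1/T}\eps^{2/T}$.

By Proposition \ref{prop:D} and Lemma \ref{lem:boot}, $F(s+c)\le e^{-\sqrt d/3}$, because $d^2c\le\theta_*^{1/4}-1$. If $F(s+c)\ge\eps$, then \eqref{eq:b} and \eqref{eq:second} give
\[
F(s)\les F(s+c)\,d^{4A'+4}\big(e^{-\sqrt d/3}+\eps^{1/T}\big),
\]
so that $F(s)\le F(s+c)/2$ for large $d$. Iterating $d^2$ times, we find $F(0)\le\max(\eps,2^{-d^2})=\eps$.
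\end{proof}

\begin{proposition}\label{prop:dense}
Let $m=4A+2$ and $A'\ge1$. There is $B_0=B_0(A)\ge1$ such that, if $q\le A'$ and $d$ is large in terms of $A,A'$, then $\eta(\theta)\le\theta^{-m}$ for all $\theta\ge e^{B_0d}$.
\end{proposition}
\begin{proof}
We set
\[
\eps=\theta^{-m-1},\qquad\delta=\theta^{-3m},\qquad T=\theta^{\frac1{48A}},\qquad\gamma=T^{-2},
\]
and define $\sigma$ by $(e/\sigma)^{d/2}=\gamma^3$. By Gaussian concentration, $G_{4\sigma}$ has mass at most $\delta$ outside the ball of radius $\rho=2\sqrt\sigma(1+\sqrt{6m\log\theta/d})$. If $B_0$ is large,
\[
c:=\rho^p\le(4e)^{Ad/2}\theta^{1/8}\exp\big(A\sqrt{6md\log\theta}\big)\le\theta^{1/4}.
\]
Write $U_y=U(y,\Pi-y)$ for the blue points $y\in\Pi$. These marginal contributions are part of an optimal dual solution of the assignment problem, see \cite{Le}. That is, set $P_x=w(x,y)-U_y$ if the red point $x$ is matched to $y$, and $P_x=\xi_x$ if it is unmatched. Then $P_x+U_y\ge w(x,y)$ for all pairs. For $a\in[0,\theta)$ let
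\[
S_a=\{y:U_y>a\},\qquad R_a=\{x:P_x<\theta-a\}.
\]
We identify a stationary set $S$ of points of one color with its counting measure. We denote its expected density by $\den S$, and let $Q(S)=\EE[(G_{2\sigma}*S)(0)^2]$, where the Gaussians are periodized.

\smallskip
\textit{Step 1.} [Smoothing] For $s\in\{\sigma,2\sigma\}$ we have $G_s\les\gamma^3$. By Bernstein's inequality, the convolution of $G_s$ with all the points of one color lies in $[1-\gamma,1+\gamma]$, except with probability $2e^{-1/(C\gamma)}$. Hence, for every $S$,
\begin{equation}\label{eq:crude}
\EE[(G_s*S)(0)^2]\le(1+\gamma)\den S+\delta.
\end{equation}
We claim that if $S$ is one of the sets $S_a$ or its complement among the blue points, and $\theta^{-m-1}\le\den S\le\frac34$, then
\begin{equation}\label{eq:gain}
Q(S)\le\Big(1-\frac1{9T}\Big)\den S.
\end{equation}
Indeed, $\mathcal V(l)=\Var(G_{l\sigma}*S(0))$ is log-convex in $l$. By \eqref{eq:crude},
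\[
\mathcal V(1)\le\mathcal V_1:=(1+\gamma)\den S+\delta-\den S^2,\qquad\text{and}\qquad\mathcal V_1\ge\den S/4.
\]
By the Mecke formula and Lemma \ref{lem:average}, $\mathcal V(T+1)\les T^{-d/2}(\eps\tau)^{-2}+\varpi(\tau)$. With $\tau=\theta^{-A(A'+3m+2)}$ and $d$ large, this gives $\mathcal V(T+1)\le\delta\le\mathcal V_1/e$. Therefore $\mathcal V(2)\le e^{-1/T}\mathcal V_1\le\mathcal V_1-\den S/(8T)$, and \eqref{eq:gain} follows.

\smallskip
\textit{Step 2.} [Expansion] Let $S,S'$ have opposite colors, and assume that $S'$ contains all the points of its color within distance $\rho$ of $S$. Let $S''$ be the complement of $S'$ in its color. Since $G_{2\sigma}*G_{2\sigma}=G_{4\sigma}$, the choice of $\rho$ gives $\EE[(G_{2\sigma}*S)(G_{2\sigma}*S'')]\le\delta$. By the concentration bound of Step 1,
\begin{equation}\label{eq:expand}
(1-\gamma)\den S-2\delta\le\EE[(G_{2\sigma}*S)(G_{2\sigma}*S')]\le\sqrt{Q(S)Q(S')}.
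\end{equation}
Assume that $\den S\ge\theta^{-m}/2$. Then \eqref{eq:crude} and \eqref{eq:expand} give $\den{S'}\ge\den S/2$. If moreover \eqref{eq:gain} holds for $S$ or for $S'$, they give $\den{S'}\ge(1+\frac1{10T})\den S$.

\smallskip
\textit{Step 3.} [Conclusion] Assume that $\eta(\theta)>\theta^{-m}$. For arbitrarily large $n$, the unmatched points of each color with zero mark then have density at least $\theta^{-m}/2$. The red ones belong to every $R_a$, and the blue ones to no $S_a$. A point of $S_a$ either has a positive mark or is matched to a point of $R_a$. With $b(a)=\den{S_a}$, we thus have
\[
\den{R_a}\ge\max\big(b(a)-\eps,\theta^{-m}/2\big),\qquad1-b(a)\ge\theta^{-m}/2.
\]
Let $a\in[c,\theta)$. By dual feasibility, every blue point within distance $\rho$ of $R_a$ belongs to $S_{a-c}$. In particular, $b(a-c)\ge\theta^{-m}/4$ by Step 2.

If $b(a-c)\le\frac34$, Step 2 applied to $S=R_a$ and $S'=S_{a-c}$ gives $b(a-c)\ge(1+\frac1{20T})b(a)$. Otherwise, we apply it to the complements of $S_{a-c}$ and $R_a$, and get $1-b(a)\ge(1+\frac1{20T})(1-b(a-c))$. Since $b$ is monotone, in both cases the ratio $b/(1-b)$ is multiplied by at least $1+\frac1{20T}$ when $a$ decreases by $c$. On $[0,\theta-2c]$ this ratio stays between $\theta^{-m}/4$ and $2\theta^m$. There is room for $\theta^{3/4}-3$ steps and $T\le\theta^{1/48}$, which is a contradiction.
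\end{proof}

\section{Removing the dilution}\label{sec:end}
We now pass from the diluted problem to the perfect matching on the cube. The argument adapts the flux estimate of \cite[Lem.\ 3.4]{GoTr} and the mixing idea of \cite[Sec.\ 5]{GoTr}. A related comparison of boundary conditions is in \cite{HuWa}.

\begin{proposition}\label{prop:complete}
Let $d\ge5$ and $p\ge1$ be fixed. If $\theta^{4/q}\eta(\theta)\to0$ as $\theta\to\infty$, then $f_\theta\to f$.
\end{proposition}
\begin{proof}
In this proof the constants depend on $d$ and $p$. Let $\mu,\lambda$ be the counting measures of $n$ red and $n$ blue uniform points in a cube $Q$ of volume $n$ and side $L$. Let $\mu',\lambda'$ be the points left unmatched in the diluted problem, and $\nu=\mu'-\lambda'$. Using the optimal matching as a competitor for the parameter $\theta/2$, we get from \eqref{eq:deriv}
\begin{equation}\label{eq:few}
\limsup_{n\to\infty}\frac1n\EE[\mu'(Q)]\le\frac{f_\theta-f_{\theta/2}}{\theta/2}\le\eta(\theta/2).
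\end{equation}

\textit{Step 1.} [The flux] For $r\in2^{-\mathbb N}L$ with $r\ge1$, let $\nu_r$ be the density obtained by averaging $\nu$ over the dyadic cubes of side $r$. We define $\mu'_r$ and $\lambda'_r$ in the same way. By symmetry $\EE[\nu]=0$, and resampling one point changes $\nu$ by at most four Dirac masses. Summing the Efron--Stein inequality over the cubes, we get $\frac1n\EE\int\nu_r^2\les r^{-d}$.

For a dyadic cube $Q'$, the difference between $\nu(Q')$ and $(\mu-\lambda)(Q')$ is at most the number of points of $Q'$ within distance $\ell$ of its boundary. Hence $\frac1n\EE\int|\nu_r|^{2p-2}\les(\ell/r)^{2p-2}$. By the Cauchy--Schwarz inequality,
\[
\frac{r^p}n\,\EE\int|\nu_r|^p\les r^{1-d/2}\ell^{p-1}\le r^{1-d/2}\theta.
\]
The function $\nu_r-\nu_{2r}$ has zero mean on each dyadic cube of side $2r$. Integrating one coordinate at a time, we write it as the divergence of a field $j_r$ with no flux through the faces of these cubes and $\|j_r\|_p\les r\|\nu_r\|_p$. Let $R\in[\theta^{4/d},2\theta^{4/d})$ be one of the dyadic scales, and $j=\sum_{R\le r<L}j_r$. Since $\nu_L=0$,
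\[
\nabla\cdot j=\nu_R\qquad\text{and}\qquad\frac1n\EE\int|j|^p\les R^{1-d/2}\theta\le\theta^{4/d-1}.
\]

\textit{Step 2.} [Mixing] The optimal matching cost is $W_p^p(\mu,\lambda)$, where $W_p$ is the Wasserstein distance. For $\zeta\in(0,1)$, we keep the diluted matching with weight $1-\zeta$. It remains to transport $\zeta\mu+(1-\zeta)\mu'$ to $\zeta\lambda+(1-\zeta)\lambda'$. We pass through the densities $\zeta+(1-\zeta)\mu'_R$ and $\zeta+(1-\zeta)\lambda'_R$, which are both at least $\zeta$. By the Benamou--Brenier formula \cite[Th.\ 5.28]{Sa}, the cost between these two is at most $\zeta^{1-p}\int|j|^p$. By the triangle inequality, the remaining cost is therefore at most a constant times
\[
\zeta W_p^p(\mu,1)+\zeta W_p^p(\lambda,1)+R^p\mu'(Q)+\zeta^{1-p}\int|j|^p.
\]
We have $\EE[W_p^p(\mu,1)]\les n$ by \cite[Th.\ 6.2]{GoTr}. With \eqref{eq:few} we obtain
\[
0\le f-f_\theta\les\zeta+\theta^{4/q}\eta(\theta/2)+\zeta^{1-p}\theta^{4/d-1}.
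\]
We let $\theta\to\infty$ and then $\zeta\to0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{theo:main}]
By Proposition \ref{prop:gap} and \eqref{eq:mftail},
\[
f-\beta\ge f_{\theta_*}-\beta_{\theta_*}-e^{-d}\ge\kappa^de^{-o(d)}.
\]
For the upper bound it is enough to consider sequences $d\to\infty$ and $p=p(d)$ along which either $q\to\infty$ or $q$ is bounded. By Lemma \ref{lem:direct} in the first case and Proposition \ref{prop:dense} in the second, Proposition \ref{prop:complete} applies for large $d$. Using \eqref{eq:deriv}, Proposition \ref{prop:gap} and $\beta_{\theta_*}\le\beta$, we get
\[
f-\beta\le\kappa^de^{o(d)}+\int_{\theta_*}^\infty\eta.
\]
If $q\to\infty$, then $16^p=e^{o(d)}$. By the monotonicity of $\eta$, \eqref{eq:etastar} and Lemma \ref{lem:direct},
\[
\int_{\theta_*}^\infty\eta\le16^p\eta(\theta_*)+C\,2^{d/2}\int_{16^p}^\infty\theta^{-q/2}d\theta\le\big(\kappa^d+2^{-3d/2}\big)e^{o(d)}.
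\]
If $q$ is bounded, we use Proposition \ref{prop:dense} and Proposition \ref{prop:sparse} with $B=B_0+1$. They give
\[
\int_{\theta_*}^\infty\eta\le e^{B_0d}\eta(\theta_*)+\int_{e^{B_0d}}^\infty\theta^{-m}d\theta\le11e^{-d}.
\]
Since $2^{-3/2}$ and $e^{-1}$ are smaller than $\kappa$, this concludes the proof.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Al} D. Aldous, \emph{The $\zeta(2)$ limit in the random assignment problem}, Random Structures Algorithms \textbf{18} (2001), 381--418.
\bibitem{AGGT} V. Armegioiu, M. Goldman, F. Grotto, and D. Trevisan, \emph{Exact asymptotics for the 2D Euclidean random matching problem}, arXiv:2609.08717.
\bibitem{BHJ} A. D. Barbour, L. Holst, and S. Janson, \emph{Poisson approximation}, Oxford University Press, 1992.
\bibitem{BaBo} F. Barthe and C. Bordenave, \emph{Combinatorial optimization over two random point sets}, S\'eminaire de Probabilit\'es XLV, Springer, 2013, 483--535.
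\bibitem{BGT} M. Bayati, D. Gamarnik, and P. Tetali, \emph{Combinatorial approach to the interpolation method and scaling limits in sparse random graphs}, Ann. Probab. \textbf{41} (2013), 4080--4115.
\bibitem{BoMa} J. H. Boutet de Monvel and O. C. Martin, \emph{Mean field and corrections for the Euclidean minimum matching problem}, Phys. Rev. Lett. \textbf{79} (1997), 167--170.
\bibitem{DoYu} V. Dobri\'c and J. E. Yukich, \emph{Asymptotics for transportation cost in high dimensions}, J. Theoret. Probab. \textbf{8} (1995), 97--118.
\bibitem{Fe} S. Feng, \emph{Fluctuations of the quadratic matching cost on the flat torus: dimensions five and higher}, arXiv:2610.14304.
\bibitem{FeMo} S. Feng and G. Mordant, \emph{Fluctuations of the quadratic matching cost on the flat torus: dimensions two, three and four}, arXiv:2609.26597.
\bibitem{GoTr} M. Goldman and D. Trevisan, \emph{Convergence of asymptotic costs for random Euclidean matching problems}, Probab. Math. Phys. \textbf{2} (2021), 341--362; arXiv:2009.04128.
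\bibitem{GuTo} F. Guerra and F. L. Toninelli, \emph{The thermodynamic limit in mean field spin glass models}, Comm. Math. Phys. \textbf{230} (2002), 71--79.
\bibitem{HMP} A. E. Holroyd, J. B. Martin, and Y. Peres, \emph{Stable matchings in high dimensions via the Poisson-weighted infinite tree}, arXiv:1708.04519.
\bibitem{HBM} J. Houdayer, J. H. Boutet de Monvel, and O. C. Martin, \emph{Comparing mean field and Euclidean matching problems}, Eur. Phys. J. B \textbf{6} (1998), 383--393.
\bibitem{HuWa} M. Huesmann and A. Wachtel, \emph{Asymptotic transportation cost of the optimal matching subject to different boundary conditions}, arXiv:2611.17066.
\bibitem{La} J. Larsson, \emph{The minimum perfect matching in pseudo-dimension $0<q<1$}, Combin. Probab. Comput. \textbf{30} (2021), 374--397.
\bibitem{LaPe} G. Last and M. Penrose, \emph{Lectures on the Poisson process}, Cambridge University Press, 2017.
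\bibitem{Le} H. B. Leonard, \emph{Elicitation of honest preferences for the assignment of individuals to positions}, J. Political Economy \textbf{91} (1983), 461--479.
\bibitem{LPS} C. Lucibello, G. Parisi, and G. Sicuro, \emph{One-loop diagrams in the random Euclidean matching problem}, Phys. Rev. E \textbf{95} (2017), 012302.
\bibitem{MePa85} M. M\'ezard and G. Parisi, \emph{Replicas and optimization}, J. Physique Lett. \textbf{46} (1985), 771--778.
\bibitem{MePa88} M. M\'ezard and G. Parisi, \emph{The Euclidean matching problem}, J. Physique \textbf{49} (1988), 2019--2025.
\bibitem{Pe} M. D. Penrose, \emph{The random minimal spanning tree in high dimensions}, Ann. Probab. \textbf{24} (1996), 1903--1925.
\bibitem{Sa} F. Santambrogio, \emph{Optimal transport for applied mathematicians}, Birkh\"auser, 2015.
\bibitem{Sh} L. S. Shapley, \emph{Complements and substitutes in the optimal assignment problem}, Naval Res. Logist. Quart. \textbf{9} (1962), 45--48.
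\bibitem{Si} B. Simon, \emph{Correlation inequalities and the decay of correlations in ferromagnets}, Comm. Math. Phys. \textbf{77} (1980), 111--126.
\bibitem{Ta} M. Talagrand, \emph{Matching random samples in many dimensions}, Ann. Appl. Probab. \textbf{2} (1992), 846--856.
\bibitem{Wa} J. W\"astlund, \emph{Replica symmetry of the minimum matching}, Ann. of Math. \textbf{175} (2012), 1061--1091.
\end{thebibliography}
\end{document}
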